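\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Rint}{\mathcal{R}^{\mathrm{int}}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GSpin}{GSpin}
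\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\title[$S$-integrality in arbitrary Newton strata]{$S$-integrality for curves in arbitrary Newton strata of GSpin Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 11G10, 14G17}

\begin{document}
\begin{abstract}
Let $C$ be a curve in the fiber of a GSpin Shimura variety of dimension at least $3$ at an odd prime $p$ of good reduction, and suppose that $C$ lies on no special divisor $Z(m)$. We determine exactly the sets $\Delta$ of positive integers for which $\bigcup_{m\in\Delta}Z(m)$ contains infinitely many points of $C$. Nothing is assumed about the Newton polygon, the monodromy or the bad reduction of $C$, and $m$ may be divisible by $p$. We also prove an asymptotic formula for the non-supersingular part of $C\cdot Z(m)$. For an almost ordinary abelian surface without real multiplication, it shows that the number of points on $Z(m)$ has exact order $m^{3/2}$ when $\left(\frac mp\right)=1$. The main new tool is a self-duality under the Fourier transform, obtained on the Fargues--Fontaine curve.
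\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be an odd prime and $\kk=\overline{\mathbb F}_p$. Let $(L,Q)$ be a maximal quadratic lattice of signature $(b,2)$, $b\ge3$, which is self-dual at $p$, and put $n=b+2$. Let $\cS$ be the fiber over $\kk$ of the associated GSpin Shimura variety, with special divisors $Z(m)$. Throughout, $C$ is a smooth connected projective curve with a nonconstant morphism to a toroidal compactification of $\cS$. We assume that the preimage $C^\circ$ of $\cS$ is nonempty and does not map into any $Z(m)$.

The K3 crystal $\LL$ on $C^\circ$ then has finite generic height $h$. Its generic slopes are $-1/h,0,1/h$, with multiplicities $h,r,h$, where $r=n-2h$. Let $U\subseteq C^\circ$ be the open set where the height is $h$. The Frobenius invariants of $\LL$ at a point of $U$ form the self-dual $\bZ_p$-lattice $T$ of rank $r$ obtained from $L\otimes\bZ_p$ by removing $h$ hyperbolic planes. We call $C$ \emph{degenerate} if the slope sequence of $F$-isocrystals
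\[0\to\LL_{-1/h}\to\LL_{\le0}\to\LL_0\to0\]
splits over $U$. We let $m_C$ be the prime-to-$p$ part of $m$ in each of the following two cases, and put $m_C=m$ otherwise:
\begin{itemize}
\item[(R1)] $T$ is anisotropic;
\item[(R2)] $r=2$, and on some finite \'etale cover of $C^\circ$, defined over a finite field, $\LL[1/p]$ is the direct sum of two isotropic overconvergent $F$-isocrystals.
\end{itemize}
Both cases require $r\le2$. The model for (R2) is the non-ordinary locus of a Picard modular surface at a split prime. Our main result is the following.

\begin{theorem}\label{T:main}\leavevmode
\begin{enumerate}
\item If $C$ is degenerate, or if $T$ does not represent $m$, then $U\cap Z(m)=\emptyset$.
\item For every $B$, the union of the sets $U\cap Z(m)$ with $m_C\le B$ is finite.
\item If $C$ is nondegenerate, $T$ represents $m$ and $m_C$ is sufficiently large, then
\[\#\big(U\cap Z(m)\big)\gg m_C^{1/(4b)}.\]
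\end{enumerate}
Hence $\bigcup_{m\in\Delta}Z(m)$ contains infinitely many points of $C$ if and only if $C$ is nondegenerate and $m_C$ is unbounded on the set of $m\in\Delta$ represented by $T$.
\end{theorem}

When points are counted with multiplicity there is an asymptotic formula. Let $l_P(m)$ be the local intersection number at $P$ of $C$ with the closure of $Z(m)$. Let $q_L(m)$ be the $m$-th coefficient of the Eisenstein series of weight $n/2$ attached to $L$, so that $|q_L(m)|\asymp m^{b/2}$.

\begin{theorem}\label{T:asymp}
Suppose that $C$ is nondegenerate. There is a function $c(m)$, depending only on $m(\bZ_p^\times)^2$, such that for every finite set $S\subset C$ containing the supersingular points,
\[\sum_{P\notin S}l_P(m)=c(m)\,|q_L(m)|+o(m^{b/2})\qquad\text{as }m_C\to\infty.\]
On the integers primitively represented by $T$, the function $c$ is bounded below by a positive constant.
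\end{theorem}

\subsection{$S$-integrality conjectures}
Motivated by the theorem of Baker, Ih and Rumely \cite{BIR}, Jiang \cite[Question 1.6]{J} asked when only finitely many special divisors miss a given affine curve. Theorem~\ref{T:main} answers this for the Shimura varieties $\cS$ above. The closest earlier results are these.
\begin{itemize}
\item Jiang \cite[Theorem 1.1]{J} proved infinitude for almost ordinary curves in $\mathcal A_2$, that is, for $b=3$ and $h=2$, when $\Delta$ is an infinite set of nonzero squares modulo $p$.
\item Jiang and Shankar \cite{JS} proved it for ordinary curves, that is, for $h=1$, when $\Delta$ is an infinite set of integers prime to $p$.
\item For the union of all special divisors, infinitude was proved for ordinary curves by Maulik, Shankar and Tang \cite{MST1,MST2} and Tayou \cite{Tay}. Jiang, Shankar and Yang \cite{JSY} proved it in every finite height when the connected-\'etale sequence of the enlarged formal Brauer group does not split. Nondegeneracy is the isogeny form of their condition. The general arguments of \cite{MST2,Tay,JSY} average over $m$.
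\end{itemize}
Theorem~\ref{T:main} treats individual $m$ in every height. Even for ordinary curves, which are nondegenerate by Serre--Tate theory and have $m_C=m$, it removes the condition $p\nmid m$ from \cite{JS} when $b\ge3$. It also bounds the indices of the divisors missing $C-S$ in terms of $C$ and $\#S$ alone.

We do not treat $p=2$ or $b\le2$. The exponent $1/(4b)$ is not expected to be optimal, and we determine the number of distinct points asymptotically only when $r=1$.

\subsection{Real multiplication and splitting of reductions}
The case $r=1$ includes that of \cite{J}. There $\cS=\mathcal A_2$, $Q=x_0^2+x_1x_2-x_3x_4$ and $T=(\bZ_p,x^2)$. A point of $Z(m)$ is an abelian surface with multiplication by $\bZ[x]/(x^2-m)$, and it is non-simple when $m$ is a square.

\begin{theorem}\label{T:rankone}
Suppose that $r=1$. There is a constant $c_C>0$ such that
\[\#\big(U\cap Z(m)\big)\sim c_C\,|q_L(m)|\]
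as $m\to\infty$ through the integers prime to $p$ that are represented by $T$. In particular, an almost ordinary curve in $\mathcal A_2$ lying on no special divisor has $\asymp m^{3/2}$ points on $Z(m)$ for large $m$ with $\left(\frac mp\right)=1$. It has $\asymp X^4$ points on $\bigcup_{j\le X}Z(j^2)$.
\end{theorem}

\subsection{Outline of the proof}
We compare local and global intersections, following \cite{CO,MST1,MST2,J}. The global intersection number is $|q_L(m)|\deg\omega+o(m^{b/2})$, where $\omega$ is the Hodge bundle. Moreover $\deg\omega=\sum_Pa_P$, where $a_P$ is the normalized order of vanishing of a Hasse invariant. Two estimates are needed.

The first says that no single special endomorphism deforms too far along $C$. The idea of deducing this from the algebraicity of formal special endomorphisms and Diophantine approximation is due to Jiang and Shankar \cite{JS}. They use the Mumford--Tate theorem of \cite{J2} for ordinary curves and the subspace theorem. We construct, in every height, a number field acting on all the lattices of special endomorphisms. Liouville's inequality then suffices, and it is uniform in the point.

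The second says that a supersingular point $P$ contributes a definite amount less than $a_P|q_L(m)|$. In \cite{J,JSY} estimates of this kind come from explicit computations of decaying lattices. We instead attach to the formal curve at $P$ a Lagrangian subbundle of a trivial bundle on the Fargues--Fontaine curve. It produces a chain of lattices that is invariant under the Fourier transform, and a computation with Gauss sums gives the inequality for all $h$ and $m$ at once (Theorem~\ref{T:local}). This use of the Fourier transform is similar in spirit to the local modularity of Li and Zhang \cite{LZ}.

\subsection{Organization of the paper}
Sections \ref{S:prelim} and \ref{S:int} contain background and lattice point counting. Section~\ref{S:alg} constructs the number field, and \S\ref{S:decay} proves the first estimate. The second is proved in \S\ref{S:ss}, and the main theorems in \S\ref{S:main}.

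\subsection{Notation}
All Frobenius maps are written $\varphi$. We write $t$ for a uniformizer of $C$ at the point under consideration. Implied constants may depend on $C$, $L$ and $p$. Fix a character $\psi$ of $\bQ_p$ with kernel $\bZ_p$. Quadratic spaces over $\bQ_p$ carry the resulting Fourier transform and self-dual measure, and $\Lambda^\vee$ denotes the annihilator of a closed subgroup $\Lambda$. We put $L_p=L\otimes\bZ_p$.

\section{Preliminaries}\label{S:prelim}
\subsection{Special endomorphisms}\label{ss:special}
We refer to \cite{MP16,AGHMP}. Let $\sA$ be the Kuga--Satake abelian scheme, with crystal $\HH$, so that $\LL\subset\End(\HH)$ and $\omega=\Fil^1\LL_{\mathrm{dR}}$. If $M$ is the value of $\LL$ on a $p$-adic lift with Frobenius, we write $M^0\subset M$ for the preimage of $\Fil^0$. Then $\varphi M^0\subseteq M$ and $M/M^0=\omega^{-1}$. Our theorems are unaffected by passing to a finite \'etale cover of $C^\circ$, and we do so freely.

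For $P\in C^\circ(\kk)$, let $L_P$ and $\cL_P=\LL_P^{\varphi=1}$ be the lattices of special endomorphisms of $\sA_P$ and $\sA_P[p^\infty]$. The lattice $L_P$ is positive definite, and $L_P\otimes\bZ_p$ is saturated in $\cL_P$. For $\ell\ne p$, the space $L_P\otimes\bQ_\ell$ consists of all vectors of the $\ell$-adic realization fixed by a power of Frobenius (\cite[Theorem 6.4]{MP15}, together with \cite{Kis}). If $P$ is not supersingular, then $\rk L_P\le b$. If $P$ is supersingular, then $L_P\otimes\bZ_\ell\simeq L\otimes\bZ_\ell$ for $\ell\neq p$ and $L_P\otimes\bZ_p=\cL_P$. In that case $\cL_P[1/p]$ has the same dimension and discriminant as $L_p[1/p]$, but the opposite Hasse invariant \cite{HP}.

For $v\in\cL_P$, let $N_P(v)$ be the supremum of the $i$ such that $v$ lifts to $\kk[t]/t^i$. Then
\begin{equation}\label{eq:lP}
l_P(m)=\sum_{v\in L_P,\ Q(v)=m}N_P(v).
\end{equation}
A special endomorphism lifts along a square-zero thickening if and only if its crystalline realization lies in $\Fil^0$ \cite[Proposition 5.16]{MP16}. In particular $N_P(pv)\ge2N_P(v)$.

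\subsection{Heights and Hasse invariants}\label{ss:height}
At a geometric point of height $h$, the Newton--Hodge decomposition \cite{Katz} reads
\begin{equation}\label{eq:NH}
M=M_-\oplus(T\otimes W)\oplus M_+,
\end{equation}
where $W$ is the ring of Witt vectors of the point. Here $M_-$ and $M_+$ are isotropic and dual to each other. The module $M_-$ has a basis $e_0,\dots,e_{h-1}$ with $\varphi e_0=p^{-1}e_1$ and $\varphi e_i=e_{i+1}$ for $0<i<h$, where $e_h=e_0$. The isometry class of $T$ is read off from its discriminant. The lattices $T$ form a local system on the height $h$ stratum, which embeds in $\End(\sA[p^\infty])$ over the perfection of the stratum.

The operator $p\varphi^h$ preserves $M$ and $M^0$, and is bijective on $M/M^0$. By density it preserves $M$ and $M^0$ over the perfection of the closure of the stratum in $\cS$. There it defines a section $H$ of $\omega^{p^h-1}$, the generalized Hasse invariant (cf.\ \cite{Ogus}). For $P\in C$ put $a_P=\ord_P(H)/(p^h-1)$. Thus $a_P=0$ on $U$, $a_P\ge0$ on $C^\circ$, and
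\begin{equation}\label{eq:deg}
\sum_{P\in C}a_P=\deg\omega>0.
\end{equation}

\subsection{Period rings}\label{ss:period}
We use \cite{Ke05,KL,FF,FS}. Let $K=\kk((t^{\mathbb R}))$ be the field of Hahn series, which is algebraically closed and spherically complete. Write $\nu$, $O_K$, $\fm$ for its valuation, valuation ring and maximal ideal. For $\rho>0$ put $\nu_\rho(\sum p^i[x_i])=\inf_i(\nu(x_i)+i\rho)$, so that $\nu_{p\rho}(\varphi x)=p\nu_\rho(x)$.

Let $B$ be the completion of $W(O_K)[1/p,1/[t]]$ for all $\nu_\rho$. The Robba ring $\cR$ is the union over $\rho_0$ of the completions for $\rho\ge\rho_0$. It contains the ring $\Rint\subset W(K)$ of Witt vectors with $\nu(x_i)\ge-O(i+1)$. The function $\rho\mapsto\nu_\rho(x)$ is concave, and it is eventually nondecreasing when $x\in\Rint$. An element of $\cR$ lies in $\Rint[1/p]$ if and only if $\nu_\rho(x)/\rho$ is bounded below as $\rho\to\infty$.

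The $\varphi$-modules over $\cR$ are equivalent to the vector bundles on the Fargues--Fontaine curve, with $\varphi$-invariants corresponding to global sections. Every bundle is a direct sum of stable bundles $\cO(\lambda)$. The map
\[\fm\to B^{\varphi^d=p}=H^0(\cO(1/d)),\qquad \zeta\mapsto\sum_{j\in\bZ}p^{-j}[\zeta^{p^{dj}}]\]
is bijective, and is additive for a suitable formal group law on $\fm$. The same holds over perfectoid $K$-algebras, so $H^0(\cO(1/d))$ is a perfectoid open unit disc $\bD^{(d)}$. For the section $x$ attached to $\zeta$ we put $\theta_d(x)=\nu(\zeta)$. Then $\theta_d(px)=p^d\theta_d(x)$, and $\theta_d^{-1/d}$ is a $p$-adic norm.

\section{Compactifications and intersection theory}\label{S:int}
\subsection{Special divisors near a boundary point}\label{ss:bdry}
Let $P\in C-C^\circ$, and let $x$ be the corresponding $\kk[[t]]$-point of the compactification. The boundary charts and their special divisors are described in \cite{MP19,BZ} and \cite[\S2]{Tay}. Since $L$ is maximal, they have the following form.
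\begin{itemize}
\item In type III, there is a lattice $D$ of signature $(b-1,1)$. Put $\mathscr G=\bG_m$. The generic point of $x$ is a point of $D\otimes\mathscr G$ whose valuation is a vector of negative norm.
\item In type II, there are a positive definite lattice $D$ of rank $b-2$ and an elliptic curve $\mathscr G$ over $\kk[[t]]$. The point $x$ lies in an $\mathbb A^1$-bundle over $D\otimes\mathscr G$.
\end{itemize}
Each $v\in D$ gives a homomorphism $(v,\cdot):D\otimes\mathscr G\to\mathscr G$. Near $P$, the divisor $Z(m)$ is the sum of the kernels of these maps over $Q(v)=m$. Let $L_P$ be the group of $v\in D$ such that $u_x(v):=(v,x)$ lies in the formal group $\widehat{\mathscr G}(t\kk[[t]])$. It is positive definite of rank less than $b$. Extend $u_x$ to $L_P\otimes\bZ_p$ and put $N_P(v)=\ord_tu_x(v)$. Then \eqref{eq:lP} remains true.

The abelian variety at the generic point of $x$ is semistable. The abelian part of its Raynaud extension is zero in type III, and is isogenous to a power of $\mathscr G$ in type II. Thus $h$ is the generic height of $\widehat{\mathscr G}$, and $h\le2$. The logarithm of the local monodromy on the $\ell$-adic realization of $\LL$ is a nonzero decomposable bivector, so it has rank $2$.

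\begin{lemma}\label{L:aP}
We have $a_P\ge0$ at boundary points.
\end{lemma}
\begin{proof}
Take a component of the height $h$ stratum containing the image of $U$, and normalize its closure in the Baily--Borel compactification. If $h=1$, this variety has dimension $b\ge3$ and its boundary has dimension at most $1$. If $h=2$, it has dimension $b-1\ge2$, and its boundary lies over the finitely many supersingular points of the boundary curves. In both cases the boundary has codimension at least $2$, so a power of $H$ extends across it. A finite cover of $C$ maps to this normalization.
\end{proof}

\subsection{Global intersections and Eisenstein series}
Let $f\ge0$ be a function on a quadratic space over $\bQ_p$. For $m\ne0$, let $\delta(f,m)$ be the integral of $f$ over $\{Q=m\}$ for the measure $dv/dQ$. The Fourier transform of $\delta(f,\cdot)$ is $c\mapsto\int f(v)\psi(cQ(v))\,dv$. If $f$ is $\bZ_p^\times$-invariant, then $\delta(f,m)$ depends only on $m(\bZ_p^\times)^2$. For a lattice we write $\delta(\Lambda,m)=\delta(1_\Lambda,m)$.

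With the analogous notation at all primes, \cite{BK} gives
\[|q_L(m)|=\frac{(2\pi)^{n/2}m^{b/2}}{\Gamma(n/2)}\prod_\ell\delta(L\otimes\bZ_\ell,m).\]
Since $L$ is maximal and $n\ge5$, we have $|q_L(m)|\asymp m^{b/2}$ and $\delta(L_p,m)\asymp1$. The modularity of special divisors yields
\begin{equation}\label{eq:global}
\sum_{P\in C}l_P(m)=|q_L(m)|\deg\omega+o(m^{b/2});
\end{equation}
see \cite[Theorem 3.1 and Proposition 4.10]{Tay}, whose proof does not involve the Newton polygon of $C$.

\begin{lemma}\label{L:count}
Let $P$ be supersingular, and suppose that $N_P(v)\ll Q(v)^{n/4}$ for $0\ne v\in L_P$. Extend $N_P$ by zero to $\cL_P[1/p]$. Then
\[l_P(m)=\frac{\delta(N_P,m)}{\delta(L_p,m)}\,|q_L(m)|+o(m^{b/2}).\]
\end{lemma}
\begin{proof}
Put $L_i=\{v\in L_P:N_P(v)\ge i\}$, and let $r_i(m)$ be its representation number. Then $l_P(m)=\sum_ir_i(m)$, and only $i\ll m^{n/4}$ contribute. The index of $L_i$ is a power of $p$ and is at most polynomial in $i$. Nonzero vectors of $L_i$ have length $\gg i^{2/n}$, so the index is $\gg i^2$ by Minkowski's theorem. A Gauss sum over a $\bZ_p$-lattice $\Lambda$ satisfies $|\int_\Lambda\psi(cQ)|\le\min(\vol\Lambda,|c|^{-n/2})$. Fourier inversion therefore gives
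\[\delta(L_i\otimes\bZ_p,m)\ll i^{-2+4/n}\]
uniformly in $m$. This is summable, because $n\ge5$.

The vector valued theta series of two lattices in one genus differ by a cusp form for a unitary representation. On the standard fundamental domain, $(\operatorname{Im}\tau)^{n/4}$ times the norm of this form is bounded by a fixed power of the discriminant. Hecke's estimate and Siegel's formula now give
\[r_i(m)=\frac{\delta(L_i\otimes\bZ_p,m)}{\delta(L_p,m)}|q_L(m)|+O\big(i^{O(1)}m^{n/4}\big).\]
We use this for $i\le m^\eta$. As $n/4<b/2$, the total error is $o(m^{b/2})$ when $\eta>0$ is small.

For $i>m^\eta$, take a reduced basis of $L_i$, fix all but two coordinates, and apply the divisor bound to the remaining binary equation. This gives $r_i(m)\ll_\epsilon m^\epsilon(m^{1/2}i^{-2/n})^{n-2}$. The sum of these terms is $O(m^{b/2+\epsilon-\eta(1-4/n)})$.
\end{proof}

\section{Algebraization theorems}\label{S:alg}
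Choose a model of $C^\circ$ over a finite field. On it, $\HH[1/p]$ is a semisimple overconvergent $F$-isocrystal \cite{Pal}, and hence so is $\LL[1/p]$. After a finite \'etale cover, the monodromy group of $\HH[1/p]$ is connected \cite{DA20}. We assume this from now on. The isocrystal $M_-[1/p]$ in \eqref{eq:NH} is simple, so exactly one irreducible summand $\LL^-$ of $\LL[1/p]$ has a negative generic slope. Write
\[\LL[1/p]=\LL^-\oplus\LL^\flat,\qquad n^-=\rk\LL^-,\]
and write $v^-$ for the component of a vector $v$ in $\LL^-$.

\subsection{Formal special endomorphisms}
We use the minimal slope theorem (\cite{Tsu}, \cite[Theorem 1.2.2]{DA23}): every nonzero convergent subobject of an irreducible overconvergent $F$-isocrystal with constant slopes contains its part of minimal slope. The descent in the next proof is a crystalline version of the one in \cite[\S5]{J}; compare also \cite{JSY,JS}.

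\begin{proposition}\label{P:formal}
Let $P$ be any point of $C$, and let $w$ be a special endomorphism of $\sA[p^\infty]$ over $\kk((t))$. Then $w^-=0$.
\end{proposition}
\begin{proof}
Take $t$ to be a rational function on the model. Let $\Spec R_0$ be an affine open subset of the model of $U$ on which $t$ is \'etale and $\LL$ is free. Inside an algebraic closure $\Omega$ of $\kk((t))$, let $R_\infty$ be the union of the finite \'etale $R_0$-algebras, and put $R_1=R_\infty\cap\kk((t))$. Embed the $p$-adically complete lifts $\tilde R_0,\tilde R_1,\tilde R_\infty$ and the Cohen ring $\Gamma$ of $\kk((t))$ in $W(\Omega)$ by $t\mapsto[t]$.

Over $R_\infty^{\mathrm{perf}}$ the slope filtration splits, and the slope zero part is spanned by $\varphi$-invariants. So the coordinates of $w$ lie in $\Gamma\cap W(R_\infty^{\mathrm{perf}})$. Since $\kk((t))$ is separable over the function field, $\kk((t))\cap R_\infty^{\mathrm{perf}}=R_1$. By induction on powers of $p$, the coordinates lie in $\tilde R_1$.

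Thus $w^-$ is a horizontal $\varphi$-invariant section of $\LL^-$ over $\tilde R_\infty$. Such sections form a subrepresentation of the local system $T[1/p]$. By descent they span a unit-root subobject of $\LL^-$ on $\Spec R_0$. The restriction of $\LL^-$ to $\Spec R_0$ is still irreducible \cite[Proposition 5.3.1]{Ke07}, and its minimal slope is negative. So the subobject is zero.
\end{proof}

\begin{corollary}\label{C:deg}
The curve $C$ is degenerate if and only if $n^-=h$.
\end{corollary}
\begin{proof}
If $n^-=h$, the first step of the slope filtration of $\LL^\flat$ splits the slope sequence when $r>0$. Conversely, suppose that the sequence splits, and take $P\in U$. Unit-root isocrystals over $\kk[[t]]$ are constant, so every element of $\cL_P$ has a multiple that lifts to $\kk[[t]]$. By Proposition~\ref{P:formal}, $\LL^-$ has no slope zero part. A splitting is unique, so its existence is unaffected by our \'etale cover.
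\end{proof}

\subsection{The field of endomorphisms}
\begin{proposition}\label{P:field}
There are a number field $E$, a place $\fp\mid p$, an order $\fo\subset E$ and an action of $E\otimes\bQ_p$ on $\LL[1/p]$ with the following properties.
\begin{enumerate}
\item $\LL^-$ is the summand belonging to $\fp$, and $n^-/n=[E_\fp:\bQ_p]/[E:\bQ]$.
\item For all $P\in C^\circ$, the order $\fo$ preserves $L_P$. For $\alpha\in E$ and $v\in L_P$ we have $Q(\alpha v)\le\max_{\chi:E\to\mathbb C}|\chi(\alpha)|^2\,Q(v)$.
\item If $C\ne C^\circ$, then $\LL^\flat$ is zero, or is isotropic and dual to $\LL^-$.
\end{enumerate}
Complex conjugation permutes the eigenspaces of $E$ by duality.
\end{proposition}
\begin{proof}
Add to $L$ an orthogonal vector $e^\sharp$ of norm $1$. Let $\sA^\sharp$, $\HH^\sharp\simeq\HH^{\oplus2}$ and $\LL^\sharp$ be the objects attached to the larger lattice. Then $L_P$ consists of the special endomorphisms of $\sA_P^\sharp$ orthogonal to $e^\sharp$. Let $R$ be the endomorphism algebra of $\sA^\sharp$ over our model. By \cite[Theorem 2.6]{dJ}, $R\otimes\bQ_p$ is the endomorphism algebra of $\HH^\sharp[1/p]$.

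\emph{Step 1: rationality.} Let $I_P$ be the $\bQ$-group of self-quasi-isogenies of $\sA_P^\sharp$ that preserve the tensors. By \cite[Corollary 2.3.2]{Kis}, in every realization, including the crystalline one, $I_P$ becomes the centralizer in $\GSpin(\LL_P^\sharp)$ of a sufficiently divisible power $\pi_P$ of Frobenius. So $I_P$ is connected, reductive and of full rank. The weights of a maximal $\bQ$-torus of $I_P$ on $\HH^\sharp_P$ are the vertices of a cube, whose edges are the nonzero weights on $\LL_P^\sharp$. The vertices form a Galois stable set independent of the realization, because characteristic polynomials of endomorphisms are rational and independent of it. Hence the character of $I_P$ on $\LL_P^\sharp$ is defined over $\bQ$ and is independent of the realization.

\emph{Step 2: the weights.} Let $J\subseteq R^\times\cap I_P$ be the stabilizer of $\{\pm e^\sharp\}$. Over $\bQ_p$ it is defined by horizontal conditions, so it does not depend on $P$. An isometry of $\LL[1/p]$ extends to an isometry of $\LL^\sharp[1/p]$ of determinant $1$. A lift of this to $\GSpin$ commutes with monodromy up to sign, and the sign is trivial by connectedness. Therefore $(J/\bG_m)_{\bQ_p}$ is the isometry group of the $F$-isocrystal $\LL[1/p]$.

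Over $\overline\bQ_p$ this is a product of orthogonal, symplectic and general linear groups, one for each isotypic component up to duality. So the isotypic components are the weight spaces $\LL_\chi$ of the center $\mathsf Z$ of $J/\bG_m$. Let $\Xi$ be the set of weights. By Step 1, $\Gal(\overline\bQ/\bQ)$ permutes $\Xi$ and preserves multiplicities. Complex conjugation acts by $\chi\mapsto\chi^{-1}$, since $I_P/\bG_m$ is compact over $\mathbb R$. The weights of $\LL^-$ form one orbit of $\Gal(\overline\bQ_p/\bQ_p)$.

\emph{Step 3: transitivity.} Let $\Xi'$ be the complement of the $\Gal(\overline\bQ/\bQ)$-orbit containing these weights. The corresponding summand is self-dual and has no negative slope, so it is unit-root. Take $P\in U$. The eigenvalues of $\pi_P$ on this summand form a Galois stable set of $p$-adic units. They are quotients of Weil numbers of equal weight, so they are roots of unity. If $\Xi'\ne\emptyset$, then by \S\ref{ss:special} the rational representation $L_P\otimes\bQ$ of $\mathsf Z$ has a nonzero vector in this summand. A multiple of it lifts to $\kk[[t]]$, and $C$ lies on a special divisor. Hence $\Xi'=\emptyset$.

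We can thus write $\Xi=\operatorname{Hom}(E,\overline\bQ)$ for a number field $E$, and let $\alpha\in E$ act on $\LL_\chi$ by $\chi(\alpha)$. This gives (1). The weight projectors for conjugation by $\mathsf Z$ lie in $R\otimes R^{\mathrm{op}}\otimes\overline\bQ$ and are permuted by Galois. So $\alpha$ acts as $v\mapsto\sum x_ivy_i$, with $x_i,y_i\in R$ independent of $P$. Clearing denominators gives $\fo$. The weight spaces in $L_P\otimes\mathbb C$ are orthogonal for the Hermitian form, which proves (2).

\emph{Step 4: the boundary.} The $\ell$-adic weight spaces of $\mathsf Z$ are pure lisse sheaves. By Steps 1 and 3, their Frobenius polynomials are conjugate to one another. At a boundary point, their semisimplified local representations are then conjugate \cite[Th\'eor\`eme 9.8]{De73}. By \cite[Th\'eor\`eme 1.8.4]{De80}, the logarithm of local monodromy has the same rank on all of them. It is skew, so it has even rank on each $\LL_\chi+\LL_{\chi^{-1}}$. Its total rank is $2$, whence $\Xi=\{\chi,\chi^{-1}\}$. This proves (3).
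\end{proof}

Let $|\cdot|$ be the $p$-adic norm on $\cL_P[1/p]$ with unit ball $\cL_P$.

\begin{corollary}\label{C:Liouville}
Uniformly in $P\in C^\circ$ and $0\ne v\in L_P$, we have $|v^-|\gg Q(v)^{-n/(2n^-)}$.
\end{corollary}
\begin{proof}
The lattice $\fo v$ has rank $[E:\bQ]$, so $v^-\ne0$. Its Gram determinant is $\ll Q(v)^{[E:\bQ]}$. Write $|v^-|=p^{-k}$. The saturation of $\fo v$ in $L_P$ is an $\fo$-module whose $p$-adic completion contains $p^{-k}v^-$. It therefore contains $\fo v$ with index $\gg p^{k[E_\fp:\bQ_p]}$. Its Gram determinant is a positive integer, so $p^{2k[E_\fp:\bQ_p]}\ll Q(v)^{[E:\bQ]}$.
\end{proof}

\section{Decay of special endomorphisms}\label{S:decay}
\subsection{A formal group}\label{ss:F}
Fix $P\in C^\circ$. Let $M$ be the value of $\LL$ on $W(O_K)$, obtained from its value on $W(\kk)[[t]]$ by $t\mapsto[t]$. Choose a basis over $W(\kk)[[t]]$ whose first vector $e$ generates $M/M^0$ and whose other vectors lie in $M^0$. The following construction imitates that of Zink \cite{Zink}. It plays the role of the formal Brauer group, which Artin \cite{Artin} used in the same way to study deformations of line bundles.

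\begin{lemma}\label{L:F}
Let $\tau>0$. Every $\eta\in[t^\tau]M$ is congruent modulo $(1-\varphi)[t^\tau]M^0$ to $[z]e$ for a unique $z\in t^\tau O_K$. Modulo $t^{p\tau}$, $z$ is the coordinate of $\eta$ in $M/M^0$. The resulting addition on $\fm$ is given by a formal group law $F$ over $O_K$.
\end{lemma}
\begin{proof}
We work more generally over a flat $t$-adically complete $O_K$-algebra $A$. Put $M_A=M\otimes W(A)$. Let $M_A^0$ consist of the vectors whose $e$-coordinate is a Verschiebung $V(a)$, and set $\varphi(V(a)e)=a\cdot p\varphi(e)$. For $x\in M_A$ with coordinate $\bar x\in A$ in $M_A/M_A^0$, put $\Pi(x)=x-[\bar x]e$.

Write $\eta=[t^\tau]\eta'$. For $y\in M_A^0$, the vector $\eta-(1-\varphi)[t^\tau]y$ has the required form exactly when
\[y=\Pi\big(\eta'+[t^{(p-1)\tau}]\varphi y\big).\]
The right side is a contraction for the filtration by the ideals $W(t^jA)$. This proves the first two assertions. Taking $A=O_K\langle x,y\rangle$ shows that addition is given by a power series. Letting $\tau\to0$ shows that its coefficients lie in $O_K$.
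\end{proof}

For $z\in\fm$ put $\Sigma(z)=\sum_{j\ge0}\varphi^j([z]e)\in M\otimes B$. Every $v\in\cL_P$ extends uniquely to a $\varphi$-invariant section $\tilde v$ over $W(\kk)[1/p][[t]]$. It converges on the open unit disc, so it defines an element of $M\otimes B$.

\begin{lemma}\label{L:u}
For $v\in\cL_P$ there is $u(v)\in\fm$ with $\nu(u(v))=N_P(v)$ and $\tilde v-\Sigma(u(v))\in M^0$.
\end{lemma}
\begin{proof}
If $v$ lifts to $\kk[t]/t^i$, then $\tilde v$ is its crystalline realization over the divided power envelope of $(p,t^i)$. In particular $\tilde v$ is integral modulo $t^{i+1}$. By \S\ref{ss:special}, $v$ lifts one step further exactly when $\tilde v\in M^0$ modulo $t^{i+1}$.

If $N_P(v)=\infty$, take $u(v)=0$. If $N_P(v)=i$, write $\tilde v\equiv y+ct^ie\pmod{t^{i+1}}$, with $y\in M^0$ defined over $W(\kk)[[t]]$ and $c\in W(\kk)^\times$. Then $\eta=(1-\varphi)(\tilde v-y)=-(1-\varphi)y$ is integral and congruent to $ct^ie$. Moreover $\tilde v=y+\sum_{j\ge0}\varphi^j\eta$. Apply Lemma~\ref{L:F} to $\eta$ with $\tau=i$.
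\end{proof}

Put $M^\dagger=M\otimes\Rint$, and consider \eqref{eq:NH} over $W(K)$. By de Jong's reverse filtration (\cite[\S5]{dJ}, \cite[\S5.4]{Ke05}), the filtration $M_+\subseteq M_+^\perp$ descends to $M^\dagger$. Its graded pieces are $M_+^\dagger$, $T\otimes\Rint$ and $M_-^\dagger=\bigoplus\Rint e_i$, where $M_+^\dagger$ is dual to $M_-^\dagger$. Let $\pr:M^\dagger\to M_-^\dagger$ be the projection.

\begin{lemma}\label{L:lambda}
The series $\lambda(z)=\sum_{j\in\bZ}\varphi^j([z]\pr e)$ defines a homomorphism $\lambda:F\to\bD^{(h)}$ of perfectoid discs, with $\lambda(u(v))=\pr\tilde v$. If $(p-1)\nu(z)>a_P$, then $\theta_h(\lambda(z))=\nu(z)+a_P$.
\end{lemma}
\begin{proof}
Let $\nu^{(l)}$ be the least valuation of a Teichm\"uller coefficient of index at most $l$ in the matrix of $\pr$. Since $\pr$ commutes with $\varphi$, $p\varphi M\subseteq M$ and $\varphi^{-1}M_-\subseteq M_-$, we have $p\nu^{(l)}\ge\nu^{(l+1)}$. As $\nu^{(l)}\ge-O(l+1)$, iteration gives $\nu^{(l)}\ge0$. So $\pr e=\sum c_ie_i$ with $c_i\in W(O_K)$, and the series converges. The operator $\sum_{j\in\bZ}\varphi^j\pr$ kills $(1-\varphi)[t^\tau]M^0$, so $\lambda$ is additive. The difference $\pr\tilde v-\lambda(u(v))$ is a $\varphi$-invariant element of $M_-^\dagger$, and hence vanishes.

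Over $K$ we have $e\equiv\bar c_0e_0$ modulo $M^0$. Thus $H=\bar c_0^{\,p^h-1}$ and $\nu(\bar c_0)=a_P$. We identify $(M_-^\dagger\otimes\cR)^{\varphi=1}$ with $B^{\varphi^h=p}$ by the $e_0$-coordinate. Then $\lambda(z)=\sum_jp^{-j}\varphi^{hj}(\alpha)$, where
\[\alpha=[z]c_0+\sum_{0<i<h}\varphi^{h-i}([z]c_i).\]
A term $p^l[\zeta]$ of $\alpha$ contributes a section with $\theta_h=p^{hl}\nu(\zeta)$. This equals $\nu(z)+a_P$ for the term $[z\bar c_0]$, and is at least $p\nu(z)$ for all other terms.
\end{proof}

Put $\theta_P(v)=\theta_h(\pr\tilde v)$ for $v\in\cL_P[1/p]$. Then $\theta_P^{-1/h}$ is a seminorm, and $N_P\le\max(\theta_P,a_P)$ on $\cL_P$. The kernel $V_0$ of the seminorm consists of the vectors having a multiple that lifts to $\kk[[t]]$. So far we have used only the formal curve at $P$.

\subsection{Decay in the good locus}
\begin{proposition}\label{P:good}
Uniformly in $P\in C^\circ$ and $v\in\cL_P$, we have $N_P(v)\ll|v^-|^{-h}$. If $r=1$ and $C$ is nondegenerate, the value of $N_P$ on the generators of $\cL_P$ is the same for all but finitely many $P\in U$.
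\end{proposition}
\begin{proof}
The map $\pr$ kills $\LL^\flat$ for slope reasons, so $\theta_P(v)=\theta_P(v^-)$. This is finite for $v^-\ne0$ by Proposition~\ref{P:formal}. The bound follows for each single $P$, and it remains to prove uniformity on $U$. There $N_P=\theta_P$, so it suffices to bound $N_P$ on the primitive vectors of $\cL_P\cap\LL^-$.

Let $\tilde U\to U^{\mathrm{perf}}$ be the profinite \'etale cover trivializing $T$. Pull back the infinitesimal neighborhood of length $i$ of the diagonal of $U\times U$ to $\tilde U$ by the first projection, and pull back $\sA[p^\infty]$ to it by the second. Each $w\in T$ extends uniquely to a quasi-endomorphism of this $p$-divisible group. The locus $Y_i(w)\subseteq\tilde U$ over which it is an endomorphism is closed \cite[Proposition 2.9]{RZ}, and depends only on $w$ modulo $p^i$. A $\kk$-point above $P$ lies in $Y_i(w)$ if and only if $N_P(w)\ge i$.

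Let $w$ run through the compact set of primitive vectors of $T\cap\LL^-$. The sets $\{(x,w):x\in Y_i(w)\}$ form a decreasing sequence of closed subsets of a quasi-compact space. Their intersection is empty, since a nonempty closed subset of $\tilde U$ has a $\kk$-point. So one of them is empty, as required. If $r=1$, then $Y_i(w)$ is independent of the generator $w$. It descends to a closed subset of $U$, which is finite or all of $U$. This gives the last assertion.
\end{proof}

\subsection{Decay in the bad locus}
\begin{proposition}\label{P:bad}
Let $P\in C-C^\circ$ and $0\neq v\in L_P$. Then $N_P(v)\ll|Q(v)|_p^{-h}$. If $h=2$, $b\le4$ and $\LL^\flat=0$, then $N_P(v)\ll Q(v)$.
\end{proposition}
\begin{proof}
In $\widehat{\mathscr G}$ the difference $\ord([p]z)-p^h\ord z$ is a nonnegative constant once $\ord z$ is large. As above, it follows that $N_P(v)\ll\operatorname{dist}(v,V_0)^{-h}$, where now $V_0$ is spanned by the kernel of $u_x$ on $L_P\otimes\bZ_p$. We must show that $V_0$ is totally isotropic, and that it is zero in the second case.

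Suppose that $0\ne w\in L_P\otimes\bZ_p$ and $u_x(w)=0$. Choose $w_i\in L_P$ tending to $w$, and $y\in D$ with $(y,w)\ne0$. For large $i$ put $\epsilon_i=-u_x\big((w_i-w)/(y,w_i)\big)$, so that $\epsilon_i\to0$. Let $x_i$ be the translate of $x$ by $y\otimes\epsilon_i$, using a local trivialization of the $\mathbb A^1$-bundle in type II. Then $x_i\to x$ and $u_{x_i}(w_i)=0$. The generic point of $x_i$ has height $h$ and carries a special endomorphism $s_i$ of norm $Q(w_i)$. By semistability, $s_i$ is defined over $\kk((t))$.

The sheaf $T/p^j$ is finite \'etale over the height $h$ stratum, and its perfection maps to the affine scheme $\underline{\End}(\sA[p^j])$. After passing to a subsequence, the $s_i$ converge as $K$-points of $T/p^j$ for every $j$. The limit is a special endomorphism $s$ of $\sA[p^\infty]$ at the geometric generic point of $x$, with $Q(s)=Q(w)$. Since $\kk((t))$ is closed in $K$, it is defined over $\kk((t))$. By Propositions \ref{P:formal} and \ref{P:field}(3), $s$ lies in $\LL^\flat$ and $Q(w)=0$.

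In the second case $s=0$, so $s_i$ is geometrically divisible by $p^{j_i}$ with $j_i\to\infty$. Hence $x_i$ lies on $Z(Q(w_i)/p^{2j_i})$, and $u_{x_i}(w_i')=0$ for some $w_i'\in L_P$ of that norm. Now $\rk L_P\le2$, the group $\widehat{\mathscr G}(t\kk[[t]])$ is torsion free because $h=2$, and $u_{x_i}\to u_x\ne0$. So for large $i$ the kernel of $u_{x_i}$ on $L_P$ has rank one. Therefore $w_i=\pm p^{j_i}w_i'$ and $w=0$, a contradiction.
\end{proof}

\subsection{Non-supersingular local intersections}
\begin{proposition}\label{P:decay}
Suppose that $C$ is nondegenerate.
\begin{enumerate}
\item If $P$ is supersingular, then $\LL^-$ is self-dual and $N_P(v)\ll Q(v)^{n/4}$ for $0\neq v\in L_P$.
\item Uniformly in the other points $P\in C$, we have $l_P(m)\ll m^{b/2}m_C^{-1/(4b)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that, uniformly in $P$ and in $v\in L_P$ with $Q(v)=m>0$,
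\begin{equation}\label{eq:N}
N_P(v)\ll m^{b/2}m_C^{-1/4}.
\end{equation}
For $P\in C^\circ$, Proposition~\ref{P:good} and Corollary~\ref{C:Liouville} give $N_P(v)\ll m^\kappa$ with $\kappa=hn/(2n^-)$. If $\LL^-$ is self-dual, then $n^-\ge2h$ and $\kappa\le n/4\le b/2-1/4$. This is the case if $C$ has a supersingular point: then $\det\LL^-$ has slope zero, so $\LL^-$ also contains the slope $1/h$. This proves (1).

If $\LL^-$ is not self-dual, then $n\ge2n^-$, $n^->h$ and
\[\frac b2-\kappa=\frac{(n^--h)\,n}{2n^-}-1.\]
This is at least $1$ if $n^-\ge h+2$. If $n^-=h+1$, the slope zero part of $\LL^-$ has rank one. Then $E_\fp=\bQ_p$ and $n/n^-$ is an integer, so $b/2-\kappa\ge1/2$ unless $n=2h+2$. That remaining case is (R2). There $\LL^\flat$ is isotropic, so $|m|_p\ll|v^-|$ and $N_P(v)\ll|m|_p^{-h}=(m/m_C)^{b/2}$.

At a boundary point, the first bound of Proposition~\ref{P:bad} gives \eqref{eq:N} if $h<b/2$ or if (R2) holds. Otherwise $h=2$ and $b\le4$, and $\LL^\flat=0$ by Proposition~\ref{P:field}(3). Then the second bound applies.

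Now let $P$ be non-supersingular. By \eqref{eq:N} applied to differences, the vectors $v\in L_P$ with $N_P(v)\ge i$ are at mutual distance $\gg i^{1/b}$. As $\rk L_P\le b$, at most $O((1+m^{1/2}i^{-1/b})^{b-1})$ of them lie on the sphere $Q=m$. Summing over $i\ll m^{b/2}m_C^{-1/4}$ gives (2).
\end{proof}

\section{Estimation of supersingular intersections}\label{S:ss}
\subsection{Overview}
In this section $P$ is supersingular and $V=\cL_P[1/p]$. Recall the subspace $V_0\subseteq V$ from \S\ref{ss:F}. The following theorem depends only on the formal curve at $P$.

\begin{theorem}\label{T:local}
There is a continuous function $\Phi\ge0$ on $T[1/p]$, whose zero set is a subspace of dimension $\dim V_0$, such that for all nonzero $m\in\bZ_p$,
\[\delta(N_P,m)+\delta(\Phi1_T,m)\le a_P\,\delta(L_p,m).\]
\end{theorem}

We construct a function $N^*$ and a number $a^*$ for which equality holds (Proposition~\ref{P:Gauss}). We then show that $N_P\le N^*$ and $a_P\ge a^*$ (Proposition~\ref{P:compare}).

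\subsection{Homomorphisms of discs}
Write $\bD_s$ for the closed disc $\{\nu\ge s\}$ in the perfectoid open unit disc.

\begin{lemma}\label{L:disc}
Let $f$ be a nonzero homomorphism between perfectoid open unit discs, each equipped with a formal group law over $O_K$. Let $\beta(s)$ be the Gauss valuation of $f$ on $\bD_s$. Then $f(\bD_s)=\bD_{\beta(s)}$ on points over any algebraically closed, spherically complete extension of $K$. The groups $\bD_s\cap\ker f$ are profinite and independent of the extension. For a suitable Haar measure on $\ker f$, we have $\beta'(s)=\vol(\bD_s\cap\ker f)$ for almost all $s$.
\end{lemma}
\begin{proof}
The function $\beta$ is piecewise linear, strictly increasing and unbounded. Define the degree of $f$ on a closed disc as the largest exponent among the dominant terms of its expansion there. On $\bD_s$ this is the left derivative of $\beta$.

Let $s<s'$. On $\bD_s$, approximate $f$ with an error of valuation greater than $\beta(s')$ by a $p$-power root of a polynomial. This shows that every closed disc of radius $\beta(s')$ in $\bD_{\beta(s)}$ has as preimage a nonempty finite union of closed discs. Letting $s'\to\infty$ and using spherical completeness, we obtain surjectivity.

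By counting zeros of the polynomial, the degrees of the discs lying over $\bD_{\beta(s')}$ add up to the degree on $\bD_s$. These discs are the translates of $\bD_{s'}$ by elements of the kernel, so they all have the same degree. Hence $[\bD_s\cap\ker f:\bD_{s'}\cap\ker f]=\beta'(s)/\beta'(s')$, and the remaining assertions follow.
\end{proof}

\subsection{Self-duality}
\begin{proposition}\label{P:dual}
Let $Y'$ be a quadratic space of dimension $2d$ over $\bQ_p$, and let $Y'\otimes\cO\to\cO(1/d)$ be a surjection with Lagrangian kernel. Put
\[Y'_s=\{y\in Y':\theta_d(y)\ge s\},\qquad s^*=\int_s^\infty\vol(Y'_u)\,du.\]
Then $s\mapsto s^*$ is a decreasing involution of $(0,\infty)$ with $(p^ds)^*=p^{-d}s^*$. For almost all $s$ we have $(Y'_s)^\vee=Y'_{s^*}$.
\end{proposition}
\begin{proof}
The kernel is $\cO(-1/d)$, so $Y'$ injects into $H^0(\cO(1/d))$ and the $Y_s'$ are lattices. Consider the Schwartz function $f_0=\int_1^{p^d}1_{Y_s'}\,ds$. On $Y'-\{0\}$ we have
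\[\theta:=\theta_d=\sum_{j\in\bZ}p^{dj}f_0(p^{-j}\,\cdot),\qquad
\theta^\sharp:=\int_0^\infty\vol(Y_s')1_{(Y_s')^\vee}\,ds=\sum_{j\in\bZ}p^{dj}\hat f_0(p^{-j}\,\cdot).\]
Both functions are locally constant and homogeneous of degree $-d$. For a $d$-dimensional subspace $A$ with a Haar measure, write $\oint_A$ for the integral over $(A-\{0\})/p^\bZ$. By the Poisson formula, for matching measures,
\begin{equation}\label{eq:radon}
\oint_{A^\perp}\theta=\int_{A^\perp}f_0=\int_A\hat f_0=\oint_A\theta^\sharp.
\end{equation}

\emph{Step 1: determinants.} Let $y_1,\dots,y_d$ be a basis of $A$, and give the lattice it spans volume $1$. Its determinant is a section of $\det\cO(1/d)\simeq\cO(1)$. We claim that
\begin{equation}\label{eq:det}
\theta_1(y_1\wedge\dots\wedge y_d)=c\oint_A\theta
\end{equation}
with $c>0$ independent of the $y_i$. A subsheaf of $\cO(1/d)$ of rank less than $d$ that is generated by sections has slopes in $[0,1/d)$, so it is trivial. Hence the homomorphism $\bD^{(d)}\to\bD^{(1)}$, $x\mapsto y_1\wedge\dots\wedge y_{d-1}\wedge x$, has kernel $A'=\langle y_1,\dots,y_{d-1}\rangle$. Its function $\beta$ satisfies $\beta(p^ds)=p\beta(s)$. For some Haar measure on $A'$, Lemma~\ref{L:disc} gives
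\[\theta_1(y_1\wedge\dots\wedge y_d)=\int_0^\infty1_{\bD_s+A'}(y_d)\,\beta'(s)\,ds=\int_{A'}\theta(y_d+y)\,dy.\]
The last integral is proportional to $\oint_A\theta$. So the ratio $c$ in \eqref{eq:det} does not depend on $y_d$. By symmetry it depends on none of the $y_i$.

\emph{Step 2: the Hodge star.} The Pl\"ucker vector of a Lagrangian subbundle is an eigenvector for the Hodge star on $\bigwedge^dY'$. The eigenvalue is a global unit, so it lies in $\bQ_p^\times$. Rescale the volume form so that the eigenvalue is $1$. Then the square of the star is $1$, so the volume form has unit discriminant and defines the self-dual measure. The star carries $\det A$ to $\det A^\perp$, preserves the left side of \eqref{eq:det}, and matches the measures as in \eqref{eq:radon}. Therefore $\oint_A\theta=\oint_{A^\perp}\theta=\oint_A\theta^\sharp$ for every $A$.

\emph{Step 3: Radon inversion.} Fix a lattice in $Y'$. Let $f_1$ equal $\theta-\theta^\sharp$ on its primitive vectors and $0$ elsewhere. Then $f_1$ integrates to zero over every $A$. Averaging over the $A$ contained in a hyperplane, under the automorphism group of its lattice, shows that $f_1$ integrates to zero over every linear hyperplane. So $\hat f_1$ integrates to zero over every line through the origin. The Fourier transform of the locally integrable function $y\mapsto\int_{\bQ_p}f_1(cy)|c|^{2d-2}\,dc$ is $y\mapsto\int_{\bQ_p}\hat f_1(cy)\,dc=0$. On primitive vectors the former function is a nonzero multiple of $f_1$. Hence $\theta=\theta^\sharp$.

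Finally, $\theta^\sharp(y)=s(y)^*$, where $s(y)=\inf\{s:y\in(Y_s')^\vee\}$. Thus $\theta=\theta^\sharp$ says that $(Y_s')^\vee=Y'_{s^*}$ outside a discrete set of $s$. It follows that $(s^*)^*$ has derivative $1$, and it tends to $0$ with $s$. The scaling rule follows from $Y'_{p^ds}=pY_s'$.
\end{proof}

\subsection{The chain attached to $P$}
The map $v\mapsto\tilde v$ is an isometry, so it identifies $V\otimes B$ with $M\otimes B$. The reverse filtration thus gives an isotropic subbundle $\cO(-1/h)\subset V\otimes\cO$. The quotient $\cF$ sits in an exact sequence
\[0\to T[1/p]\otimes\cO\to\cF\to\cO(1/h)\to0.\]
Give $Y=V\oplus T[1/p]$ the form $Q(v,w)=Q(v)-Q(w)$. The surjection $Y\otimes\cO\to\cF$, $(v,w)\mapsto v-w$, has a Lagrangian kernel, which is therefore isomorphic to $\cF^\vee$. Put $X=H^0(\cF)$, and let $\iota:Y\to X$ be the map on sections.

The bundle $\cF$ is generated by sections and has degree $1$. So $\cF\simeq\cO(1/d)\oplus\cO^{d_0}$ for some $d,d_0$. Let $X^0=H^0(\cO(1/d))\subseteq X$. The kernel $I$ of $\iota$ is isotropic of dimension $d_0$, and $\iota^{-1}(X^0)=I^\perp$. We have $I\cap V=I\cap T[1/p]=0$. Thus $I$ projects isomorphically onto $V_0$, and $I^\perp$ surjects onto $V$. Proposition~\ref{P:dual} applies to $Y'=I^\perp/I$.

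The homomorphism $X^0\to\bD^{(h)}$ is nonzero. Its kernel $T'=T[1/p]\cap I^\perp$ has codimension $d_0$ in $T[1/p]$. Let $\beta_X$ be its function from Lemma~\ref{L:disc}, so that $\beta_X(p^ds)=p^h\beta_X(s)$. We use $\sigma=\beta_X(s)\in(0,\infty)$ as parameter and put
\[X_\sigma=\{x\in X^0:\theta_d(x)\ge s\},\qquad Y_\sigma=\iota^{-1}(X_\sigma),\qquad\Gamma_\sigma=Y_\sigma\cap T[1/p].\]
Each $\Gamma_\sigma$ is a lattice in $T'$. Transport the involution to the parameter $\sigma$. Then, almost everywhere,
\[Y_{p^h\sigma}=pY_\sigma,\qquad Y_\sigma^\vee=Y_{\sigma^*},\qquad(p^h\sigma)^*=p^{-h}\sigma^*.\]

Let $\mu_\sigma$ be the Haar measure on $Y_\sigma$ that combines the probability measure on $\Gamma_\sigma$ with the measure of $V$ on its open subgroup $Y_\sigma/\Gamma_\sigma$. By Lemma~\ref{L:disc}, $d\sigma$ is proportional to $\vol(\Gamma_\sigma)\,ds$. So $\mu_\sigma\,d\sigma=\mu|_{Y_\sigma}\,ds$ for a fixed Haar measure $\mu$ on $I^\perp$. The Poisson formula and $|ds^*|=\vol(Y_s')\,ds$ now give
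\begin{equation}\label{eq:Poisson}
\mu_\sigma(f)\,d\sigma=\mu_{\sigma^*}(\hat f)\,|d\sigma^*|
\end{equation}
for Schwartz functions $f$ on $Y$.

For $k\ge0$ let $\sigma_k$ be the solution of $\sigma=p^{hk}\sigma^*$. If $\sigma>\sigma_k$, then $Y_\sigma\subseteq p^kY_\sigma^\vee$. Since $p$ is odd, this and scaling give
\begin{equation}\label{eq:integral}
Q(Y_\sigma)\subseteq p^k\bZ_p\quad(\sigma>\sigma_k),\qquad Q(Y_\sigma)\subseteq p^{-k}\bZ_p\quad(\sigma>\sigma_k^*).
\end{equation}
The group $Y_\sigma\cap(V\oplus T)$ is compact. Its projection $\Lambda_\sigma$ to $V$ is a lattice, and $\Lambda_\sigma^\vee=\Lambda_{\sigma^*}$ because $T$ is self-dual. Put $g(\sigma)=[\Gamma_\sigma:\Gamma_\sigma\cap T]^{-1}$, which is $1$ for large $\sigma$. Taking $\Gamma_\sigma^\vee$ inside $T[1/p]$, define
\[N^*=\int_{\sigma_0}^\infty g(\sigma)1_{\Lambda_\sigma}\,d\sigma,\qquad
a^*=\sigma_0+\int_{\sigma_0}^\infty(1-g(\sigma))\,d\sigma,\qquad
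\Phi=\int_0^\infty(1-1_{\Gamma_\sigma^\vee})\,d\sigma.\]
The function $\Phi^{1/h}$ is a seminorm on $T[1/p]$. Its kernel is $T'^\perp$, of dimension $d_0=\dim V_0$.

\begin{proposition}\label{P:Gauss}
For all $m\ne0$ we have $\delta(N^*,m)+\delta(\Phi1_T,m)=a^*\delta(L_p,m)$.
\end{proposition}
\begin{proof}
Both sides are locally constant in $m$, so it suffices to show that for all $c\in\bQ_p$,
\begin{equation}\label{eq:goal}
\int_VN^*\psi(cQ)+\int_T\Phi\,\psi(cQ)=a^*\int_{L_p}\psi(cQ).
\end{equation}
By \eqref{eq:integral}, both sides are constant on $\bZ_p$. So we may assume that $|c|=p^k$ with $k\ge0$. Let $\gamma$ be the Weil index of $\psi(cQ)$ on $T[1/p]$. The index is also $\gamma$ on $L_p[1/p]$, and it is $-\gamma$ on $V$. In particular $\int_T\psi(cQ)=\gamma|c|^{-r/2}$ and $\int_{L_p}\psi(cQ)=\gamma|c|^{-n/2}$.

Consider the functions $f_c(v,w)=\psi(cQ(v))1_T(w)$ and $f_c'(v,w)=\psi(cQ(w))1_T(w)$. We can apply \eqref{eq:Poisson} to them by truncating $v$ to a large lattice. We have $\hat f_c=-\gamma|c|^{-n/2}f_{-1/c}$. For $f_c'$, formula \eqref{eq:Poisson} reads
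\begin{equation}\label{eq:G}
\mu_\sigma(f_c')\,d\sigma=G_{\sigma^*}(c)\,|d\sigma^*|,\qquad G_\sigma(c):=\int_{T\cap\Gamma_\sigma^\vee}\psi(cQ).
\end{equation}
Note that $G_\sigma(0)=g(\sigma)$.

The first term of \eqref{eq:goal} is $\int_{\sigma_0}^\infty\mu_\sigma(f_c)\,d\sigma$. For $\sigma>\sigma_k$ we have $f_c=f_c'$ on $Y_\sigma$ by \eqref{eq:integral}, and we use \eqref{eq:G}. On the range $\sigma_0<\sigma<\sigma_k$ we use \eqref{eq:Poisson}, which moves us to the range $\sigma_k^*<\sigma<\sigma_0$. There $f_{-1/c}=f_0'$ on $Y_\sigma$ by \eqref{eq:integral}, and we use \eqref{eq:G} with $c=0$. The result is
\begin{equation}\label{eq:first}
\int_VN^*\psi(cQ)=\int_0^{\sigma_k^*}G_\sigma(c)\,d\sigma-\gamma|c|^{-n/2}\int_{\sigma_0}^{\sigma_k}g(\sigma)\,d\sigma.
\end{equation}

The second term of \eqref{eq:goal} is $\int_0^\infty(\gamma|c|^{-r/2}-G_\sigma(c))\,d\sigma$. By the Poisson formula, $G_\sigma(c)$ is the average over $y\in\Gamma_\sigma$ of $\gamma|c|^{-r/2}\psi(-Q(y)/c)1_{p^{-k}T}(y)$. For $\sigma>\sigma_k^*$ the character is trivial by \eqref{eq:integral}, so $G_\sigma(c)=\gamma|c|^{-r/2}g(p^{hk}\sigma)$. Since $r/2+h=n/2$, we obtain
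\begin{equation}\label{eq:second}
\int_T\Phi\,\psi(cQ)=-\int_0^{\sigma_k^*}G_\sigma(c)\,d\sigma+\gamma|c|^{-n/2}\Big(\sigma_k+\int_{\sigma_k}^\infty(1-g(\sigma))\,d\sigma\Big).
\end{equation}
The sum of \eqref{eq:first} and \eqref{eq:second} is $\gamma|c|^{-n/2}a^*$.
\end{proof}

\subsection{Comparison with the formal group}
\begin{proposition}\label{P:compare}
We have $N_P\le N^*$ and $a_P\ge a^*$.
\end{proposition}
\begin{proof}
\emph{Step 1: a lift of $\lambda$.} For $z\in\fm$, the equation $(1-\varphi)y=[z]e$ has a solution in $M^\dagger/M_+^\dagger$, unique modulo $T$. Indeed, on the quotient $M_-^\dagger$ we apply $-\sum_{j\ge1}\varphi^{-j}$. On $T\otimes\Rint$ we solve Artin--Schreier--Witt equations, whose solutions are again overconvergent. Put
\[\xi(z)=\Sigma(z)-y\in X/T.\]
The same formula, applied to any vector of $[t^\tau]M$ in place of $[z]e$, is additive and kills $(1-\varphi)[t^\tau]M^0$. So $\xi$ is a homomorphism. It lifts $\lambda$, and $\xi(u(v))=\iota(v)$ modulo $T$ by Lemma~\ref{L:u}. The construction works over an affinoid perfectoid $K$-algebra after a pro-\'etale cover. Thus $\xi:F\to X/T$ is a morphism of pro-\'etale sheaves.

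\emph{Step 2: its image.} Let $\beta$ be the function of Lemma~\ref{L:disc} for $\lambda$. Write $F_\tau$ for the disc $\bD_\tau$ in $F$, and put $\sigma=\beta(\tau)$. We claim that
\begin{equation}\label{eq:image}
\xi(F_\tau)=(X_\sigma+T)/T.
\end{equation}
The closed discs $H_1=F_\tau$ and $H_2=X_\sigma$ both surject onto $\bD_\sigma\subset\bD^{(h)}$. Let $A_i\subseteq T[1/p]/T$ be the image of the kernel of $H_i\to\bD_\sigma$. On $H_1\times_{\bD_\sigma}H_2$, the difference of the two maps to $X/T$ is a locally constant function $\epsilon$ with values in $T[1/p]/T$. Modulo $A_1$ it factors through the projection to $H_2$, which is a surjection of compact Berkovich spaces. Since $H_2$ is connected, $\epsilon$ takes values in $A_1$. By symmetry it takes values in $A_2$. This proves \eqref{eq:image}.

\emph{Step 3: $Q$ is integral on $\Lambda_\sigma$.} Let $v\in\Lambda_\sigma$. By \eqref{eq:image}, $\iota(v)\equiv\xi(z)$ for some $z$. So $x=\Sigma(z)-\tilde v\in M\otimes B$ can be written as $y+x_+$, with $y,\varphi y\in M^\dagger$ and $x_+\in M_+^\dagger\otimes\cR$. Then $\eta=(1-\varphi)x_+$ lies in $M_+^\dagger$. In the basis dual to the $e_i$, we have $\nu_{p\rho}(x_+)\ge\min(p\nu_\rho(x_+),\nu_{p\rho}(\eta))$. Hence $\nu_\rho(x_+)/\rho$ is bounded below, and $x_+\in M_+^\dagger[1/p]$. As $\varphi$ is topologically nilpotent on $M_+$, the vector $x_+=\sum_{j\geq0}\varphi^j\eta$ is integral. Thus $x\in M^\dagger$.

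The concave function $\nu_\rho(x)$ is therefore nondecreasing on all of $(0,\infty)$. For small $\rho$ we have $\nu_\rho(\Sigma(z))\ge0$. Lemma~\ref{L:u}, applied to a multiple of $v$, gives $\nu_\rho(\tilde v)\ge-O(\rho)$. So $\nu_\rho(x)\ge0$ for all $\rho$, and then $\nu_\rho(\tilde v)\ge0$ for small $\rho$. It follows that $Q(v)\in\bZ_p$.

\emph{Step 4: conclusion.} Put $\sigma_P=\lim_{\tau\to0}\beta(\tau)$. If $\sigma_P<\sigma_0$, take a general $\sigma$ between them. Then $\Lambda_\sigma$ is integral and contains $\Lambda_{\sigma^*}=\Lambda_\sigma^\vee$, so it is self-dual. But $V$ contains no self-dual lattice, by its Hasse invariant. Hence $\sigma_P\ge\sigma_0$.

By Lemma~\ref{L:lambda}, $\beta(\tau)=\tau+a_P$ for large $\tau$, and $\ker\lambda$ is discrete. Lemma~\ref{L:disc} then gives $\beta'(\tau)=\#(F_\tau\cap\ker\lambda)$. By \eqref{eq:image}, this group surjects onto $(\Gamma_\sigma+T)/T$. So $d\tau\le g(\sigma)\,d\sigma$. Also, if $N_P(v)\ge\tau$, then $u(v)\in F_\tau$ and hence $v\in\Lambda_\sigma$. Therefore
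\[N_P(v)\le\int_{\sigma_P}^\infty g(\sigma)1_{\Lambda_\sigma}(v)\,d\sigma\le N^*(v),\]
\[a_P=\lim_{\tau\to\infty}(\beta(\tau)-\tau)\ge\sigma_P+\int_{\sigma_P}^\infty(1-g(\sigma))\,d\sigma\ge a^*.\qedhere\]
\end{proof}

Propositions \ref{P:Gauss} and \ref{P:compare} prove Theorem~\ref{T:local}.

\section{Proof of the main theorems}\label{S:main}
\begin{proof}[Proof of Theorem~\ref{T:asymp}]
Put
\[c(m)=\deg\omega-\sum_{P\text{ supersingular}}\frac{\delta(N_P,m)}{\delta(L_p,m)}.\]
The asymptotic formula follows from \eqref{eq:global}, Lemma~\ref{L:count} and Proposition~\ref{P:decay}. If $C$ has no supersingular point, then $c(m)=\deg\omega>0$.

Otherwise fix a supersingular point $P$, and let $\Phi$ be its function from Theorem~\ref{T:local}. That theorem, applied at all supersingular points, together with \eqref{eq:deg} and Lemma~\ref{L:aP}, gives
\[c(m)\ge\frac{\delta(\Phi1_T,m)}{\delta(L_p,m)}\gg\delta(\Phi1_{T-pT},m).\]
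The summand $\LL^-$ is self-dual and, by nondegeneracy, has a slope zero part. So $n^->2h$. Proposition~\ref{P:formal} gives $\dim V_0\le n-n^-<r$. Thus $\Phi$ vanishes only on a proper subspace of $T[1/p]$.

The map $Q$ is a submersion on $T-pT$. Hence $\delta(\Phi1_{T-pT},m)$ extends to a continuous function of $m\in\bZ_p$. If the set of primitive vectors of norm $m$ is nonempty, it spans $T[1/p]$, because the orthogonal group of $T$ acts irreducibly on $T[1/p]$. So this continuous function is positive on the compact set $Q(T-pT)$, and is bounded below there.
\end{proof}

In this proof and below, we use nondegeneracy in the form established in the proof of Corollary~\ref{C:deg}: a splitting forces $\LL^-$ to have no slope zero part. Conversely, if $\LL^-$ has no slope zero part, then $\LL_{\le0}$ is the direct sum of $\LL_{-1/h}\subseteq\LL^-$ and the slope zero part of $\LL^\flat$. Thus the precise criterion is
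\begin{equation}\label{eq:criterion}
C\text{ is degenerate}\iff\LL^-\text{ has no slope zero part}.
\end{equation}
Numerically this means $n^-=h$ if $\LL^-$ is not self-dual, and $n^-=2h$ if it is. The numerical form in Corollary~\ref{C:deg} is to be read, and is used, only in the first case.

\begin{proof}[Proof of Theorem~\ref{T:main}]
(1) Suppose that $P\in U$ and that $v\in L_P$ has norm $m>0$. Since $\cL_P\simeq T$, the lattice $T$ represents $m$. By Corollary~\ref{C:Liouville}, $v^-$ is a nonzero vector of slope zero in $\LL^-_P$. The Newton polygon of $\LL^-$ is constant on $U$, so $C$ is nondegenerate by \eqref{eq:criterion}.

(2) Each set $U\cap Z(m)$ is finite, so only a nondegenerate curve satisfying (R1) or (R2) needs an argument. In case (R1), a vector of $T$ whose norm is divisible by $p$ lies in $pT$. Hence $U\cap Z(m)$ is empty or equal to $U\cap Z(m_C)$.

In case (R2), $n^-=h+1=n/2$. By Proposition~\ref{P:field}, $E$ is imaginary quadratic and $p$ splits in it. Choose $\alpha\in\fo[1/p]^\times$ of norm $1$ with $k=\ord_\fp\alpha>0$. It acts by isometries on every $L_P[1/p]$. For $P\in U$, the lattice $\cL_P$ is the sum of its two isotropic lines, and $\alpha$ scales them by elements of valuations $k$ and $-k$. Let $v\in L_P$ have norm $m$. Multiplying $v$ by powers of $\alpha$ and $p$, we obtain a vector of $L_P$ whose two components have valuations $i$ and $0$, with $0\le i<2k$. Its norm is $p^im_C$. Thus $U\cap Z(m)\subseteq\bigcup_{0\le i<2k}Z(p^im_C)$.

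(3) If $T$ is isotropic, it represents every $m$ primitively. If it is anisotropic, we may replace $m$ by $m_C$, which is then represented primitively. In both cases Theorem~\ref{T:asymp} gives $\sum_{P\in U}l_P(m)\gg m^{b/2}$ once $m_C$ is large. By Proposition~\ref{P:decay}(2), the sum has $\gg m_C^{1/(4b)}$ nonzero terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rankone}]
As $n=2h+1$ is odd, Frobenius has a fixed vector at every point. So $L_P\ne0$ for $P\in U$, and $C$ is nondegenerate by Theorem~\ref{T:main}(1). The integers $m$ in the statement lie in one class modulo $(\bZ_p^\times)^2$, on which $c(m)$ is a positive constant $c$.

Let $P\in U\cap Z(m)$. The lattice $L_P$ has rank one, so it has exactly two vectors of norm $m$, and each generates $\cL_P$. By Proposition~\ref{P:good}, there is an integer $N_C$ such that $l_P(m)=2N_C$ unless $P$ belongs to a fixed finite set. Theorem~\ref{T:asymp} now gives the asymptotic formula with $c_C=c/(2N_C)$.

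For $\mathcal A_2$, put $f(j)=\#(U\cap Z(j^2))$. Then $f(j)\ll j^3$, and $f(j)\gg j^3$ for large $j$ prime to $p$. If $P\in U$ lies on some $Z(j^2)$, a generator of $L_P$ has square norm $j_P^2$, and $P\in Z(j^2)$ exactly when $j_P\mid j$. Let $\pi(X)$ be the number of such $P$ with $j_P\le X$. Clearly $\pi(X)\ll X^4$. Separating the points with $j_P\le\epsilon X$, we get
\[X^4\ll\sum_{j\le X}f(j)=\sum_P\Big\lfloor\frac X{j_P}\Big\rfloor\le O(\epsilon^3X^4)+\epsilon^{-1}\pi(X).\]
Taking $\epsilon$ small gives $\pi(X)\gg X^4$.
\end{proof}

\end{document}
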